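\documentclass[a4paper,11pt]{article}

\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\title{Twisted Simpson correspondence for Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newenvironment{rmk}[1][Remark]{\begin{trivlist}\item[\hskip\labelsep{\bfseries #1}]}{\end{trivlist}}

\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
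\newcommand{\Db}{\mathrm D^b}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\REnd}{\mathrm{REnd}}
\newcommand{\cEnd}{\mathcal End}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\maketitle

\begin{abstract}
At a root of unity, the twisted Weyl algebra becomes after completion an endomorphism algebra over its center.
Duality for integrable systems predicts a global phenomenon of the same kind, but the singular fibers stand in the way.
Given a Lagrangian fibration on a projective hyperk\"ahler manifold $X$, we choose a twisted quantization of $X$ and show that the modules supported on the fibers are governed by Cohen--Macaulay orders of finite global dimension.
When $X$ has Picard number two, we split these orders and identify their centers with the completed local rings of another hyperk\"ahler manifold.
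The whole derived category of the quantization is then equivalent to the derived category of this manifold.
Nothing is assumed about the singular fibers or the deformation type of $X$.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsection*{Motivation}

An algebraic Simpson correspondence describes the modules over a noncommutative ring as sheaves on a commutative space.
After the work of Ogus and Vologodsky \cite{OV} in positive characteristic, the following version at a root of unity was obtained in \cite{GLQ}, to which we refer for the vocabulary:

\begin{thm}[Gros--Le Stum--Quir\'os]\label{GLQ}
Over a $q$-divisible ring of $q$-characteristic $p>0$, let $A$ be a twisted algebra with a coordinate which the twist multiplies by $q$, and let $A'\to A$ be an adapted $p$-Frobenius.
Then the completed twisted Weyl algebra of $A$ is a split Azumaya algebra over its center.
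Consequently, quasi-nilpotent twisted derivations on $A$-modules correspond to quasi-nilpotent Higgs fields on $A'$-modules.
\end{thm}

The proof has three steps: find the center, split the algebra over it, and apply Morita equivalence.
The statement is local.
Bezrukavnikov and Braverman \cite{BB} showed that in positive characteristic the same steps give a global duality along the smooth fibers of the Hitchin system.
More generally, one expects a quantized integrable system to be derived equivalent to a commutative space, whose points are the simple modules supported on the fibers (see \cite{KW,DP,ABP}).

The usual approach is to construct first a classical Fourier--Mukai equivalence and then to deform it \cite{BBP,Toda,ABP}.
One must therefore extend the Fourier--Mukai kernel across the singular fibers.
This has been done for elliptic surfaces \cite{Bri}, for compactified Jacobians of integral planar curves \cite{Ari}, and for certain fibrations of $K3^{[n]}$ and OG10 type (see \cite{ADM,HS}), by using the particular geometry of each case.

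We will see that the singular fibers need not be examined at all if one quantizes first.
Let $k$ be an algebraic closure of $\mathbb C((h))$.
A quantization $\cQ$ of $X$ has a $k$-linear derived category $\cD$ of coherent modules, and we call a module \emph{vertical} when it is supported on finitely many fibers (precise definitions are in section \ref{sechol}).

\begin{thm}\label{main}
Let $f:X\to B$ be a Lagrangian fibration on a projective hyperk\"ahler manifold of dimension $2n$.
There exists a quantization $\cQ$ of $X$ with the following properties.
\begin{enumerate}
\item The category of vertical modules is a direct sum of categories of finite length modules over algebras $\Lambda=\End_Z(P)$.
Here $Z$ is a complete normal local domain of dimension $2n$, the $Z$-module $P$ is reflexive, and $\Lambda$ is Cohen--Macaulay of global dimension $2n$.
\item Assume that $X$ has Picard number two.
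Then there exist a projective hyperk\"ahler manifold $X^\sharp$ over $k$, of Picard number one and deformation equivalent to $X$, and an equivalence
\[
\Db(X^\sharp)\simeq\cD .
\]
It identifies sheaves of finite length with vertical modules.
\end{enumerate}
\end{thm}

A few comments are in order.
\begin{enumerate}
\item Two is the smallest possible Picard number, and every projective Lagrangian fibration deforms to one that attains it \cite{Mat2}.
The fibers may be reducible or nonreduced, and $f$ need not have a section.
\item The first assertion says that $\Lambda$ has the properties which define a noncommutative crepant resolution \cite{VdB}.
\item The quantization is twisted by a rational cohomology class.
Heuristically, a module on a smooth fiber $F$ has a monodromy, which is a representation of a twisted group algebra of $\pi_1(F)$.
This algebra is a tensor product of localized twisted Weyl algebras at roots of unity, so the situation over smooth fibers is that of theorem \ref{GLQ}.
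\end{enumerate}
The last comment only serves as a guide.
We keep the three steps of \cite{GLQ}, but we work in characteristic zero, and theorem \ref{main} neither uses nor contains theorem \ref{GLQ}.

\subsection*{Description}

In the first section, we realize the union of the smooth fibers as an open subset of a fine moduli space of sheaves on $X$.
In the second one, we choose the quantization in such a way that these sheaves deform, together with enough line bundles to keep the moduli space projective.
Section three introduces vertical modules and records that they have finite length.
This is the property that coherent sheaves on the fibers lack.
In section four, we deform the moduli space and obtain a functor $\Phi$ from the derived category of a smooth projective variety to $\cD$.

Section five is the heart of the paper, and it is written for an abstract Calabi--Yau category.
We observe that the identity of $\cD$ is a direct factor of the composition of $\Phi$ with its adjoint, and we use this splitting to compute the center of the category of vertical modules.
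The setting is that of \cite{BKR}, but no bound on the dimension of fiber products is needed.
The use of a splitting is inspired by Kov\'acs's criterion for rational singularities \cite{Kov}, and the depth computation by Iyama and Reiten \cite{IR}.

In section six, we adapt the degeneration argument of Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV} in order to construct $X^\sharp$.
The last section contains the Azumaya splitting and the correspondence.

\subsection*{Notations}

Throughout, $X$ is a complex projective hyperk\"ahler (that is, irreducible holomorphic symplectic) manifold of dimension $d=2n$.
We write $\sigma$ for its symplectic form and $(\ ,\ )$ for the Beauville--Bogomolov--Fujiki form.
We fix a Lagrangian fibration $f:X\to B$ onto a normal projective variety.
Its fibers have pure dimension $n$, its smooth fibers $F$ are abelian varieties, and the restriction $H^2(X,\mathbb Q)\to H^2(F,\mathbb Q)$ has rank one \cite{Mat1,Mat2,Voi}.

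Let $e$ be the pull back of an ample class of $B$, so that $(e,e)=0$.
After replacing an ample class $H$ with a multiple, we can write $H=e'+je$ with $j\in\mathbb Z$ and $(e',e')=0$.
The class $e'$ is $f$-ample.
Line bundles are often written additively.

We set $R:=\mathbb C[[h]]$ and let $R'=\mathbb C[[t]]$ run through its finite extensions in $k$.
An index $m$ denotes reduction modulo the $m$th power of the uniformizer.
A variety over $k$ is called hyperk\"ahler and deformation equivalent to $X$ if it becomes so under some field isomorphism $k\simeq\mathbb C$.
Points of varieties are closed points.
Derived categories are dg categories and functors between them are derived.
We write $\Db$ for the bounded derived category of coherent sheaves.

\section{Convolution along the fibers}

We fix a smooth dense open subset $B^\circ\subset B$ over which $f$ is smooth.
Then $U:=f^{-1}(B^\circ)$ is a torsor under an abelian scheme $A\to B^\circ$, and we have a difference map
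\[
\delta:U\times_{B^\circ}U\to A,\qquad (y,x)\mapsto x-y.
\]
We choose a relatively ample line bundle on the dual abelian scheme, and let $\mathcal E$ be the dual of its Fourier--Mukai transform.
This is a vector bundle on $A$.
We view $G:=\delta^*\mathcal E$ as a family of sheaves $G_y$ on $X$ parametrized by $y\in U$.

\begin{prop}\label{conv}
\begin{enumerate}
\item The sheaf $G_y$ is a stable and projectively flat vector bundle on the fiber $F$ through $y$, and $\chi(G_y)=1$.
On $F$, we have $\mathrm{ch}(G_y)=r\exp(ae')$, where the rank $r$ and the rational number $a>0$ do not depend on $y$.
\item The kernel $G$ defines an autoequivalence of $\Db(U)$.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite{Muk1,Muk2}, the transform of an ample line bundle is a simple semi-homogeneous bundle with antiample determinant and Euler characteristic $(-1)^n$.
Such a bundle is Gieseker stable, and it becomes a sum of copies of one line bundle under an isogeny.
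The class $c_1(G_y)$ is monodromy invariant, so it comes from $X$ by the theorem of the fixed part, and it is therefore a multiple of $e'$.
This gives the first assertion.

The second one may be checked \'etale locally on $B^\circ$, where $U\simeq A$.
The functor is then convolution with $\mathcal E$.
The Fourier--Mukai equivalence turns it into the tensor product with a shifted line bundle.
\end{proof}

Let $M$ be the projective moduli scheme of $H$-semistable sheaves on $X$ with the same Chern character as the $G_y$ (see \cite{Sim2,HL}).

\begin{prop}\label{moduli}
\begin{enumerate}
\item All the sheaves in $M$ are stable and $M$ is a fine moduli space.
\item Each of them is supported on a single fiber, and the resulting map $b:M\to B$ is continuous.
There exists a nef line bundle $\vartheta$ on $M$ whose degree on an irreducible curve vanishes exactly when $b$ is constant on it.
\item The family $G$ defines an open immersion $U\hookrightarrow M$ with image $b^{-1}(B^\circ)$.
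\end{enumerate}
\end{prop}

\begin{proof}
A proper nonzero subsheaf with the same reduced Hilbert polynomial would have an Euler characteristic strictly between $0$ and $1$.
Thus there is none, and $\chi=1$ also implies that there is a universal sheaf.
We still denote it by $G$.

Since $e\cdot H^{n-1}\cdot\mathrm{ch}_n=0$, every component of the support of a sheaf in $M$ is contracted by $f$.
A stable sheaf has only scalar endomorphisms, so it is scheme theoretically supported on one fiber.
Hence the corresponding relative moduli scheme $M^{\mathrm{rel}}\to B$ of \cite{Sim2} maps to $M$ by a finite bijective morphism.
The line bundle $\vartheta:=\det\RG(G(e))-\det\RG(G)$ becomes on $M^{\mathrm{rel}}$ the pull back of an ample class of $B$.

By proposition \ref{conv}, the map $U\to M$ is injective, and bijective on tangent spaces.
As $U$ is smooth, it is an open immersion.
Finally, let $G'\in M$ be supported on the same smooth fiber $F$ as $G_y$.
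The torsion free sheaf $G'\otimes G_y^\vee$ on $F$ is slope semistable and has the Hilbert polynomial of a trivial bundle.
By theorem 2 of \cite{Sim1}, it is an iterated extension of stable bundles with vanishing Chern classes.
On an abelian variety, these are line bundles $L\in\mathrm{Pic}^0(F)$.
We obtain a nonzero map $G_y\otimes L\to G'$, which is an isomorphism by stability.
And $G_y\otimes L$ is a translate of $G_y$ because $a\neq0$.
\end{proof}

For integers $u>0$ and $v$ such that $a(u-1)\in\mathbb Z$, we consider on $M$ the line bundle
\[
\lambda(u,v):=\det\RG\bigl(G(a(u-1)e'+ve)\bigr).
\]

\begin{lem}\label{ample}
There exist $u<u'$ such that $u^n\lambda(u',v')-u'^n\lambda(u,v)$ is ample whenever $v'-v$ is large enough.
\end{lem}

\begin{proof}
Ampleness may be checked on $M^{\mathrm{rel}}$.
The complex which defines $\lambda(u,v)$ has rank $u^n$, so our line bundle is
\[
\bigl(u^n\lambda(u',0)-u'^n\lambda(u,0)\bigr)+u^nu'^n(v'-v)\vartheta .
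\]
For $u'\gg u\gg0$, the first term is the polarization of $M^{\mathrm{rel}}$ over $B$ given by its construction as a GIT quotient (\cite{Sim2}, or sections 4.3 and 8.1 of \cite{HL}).
\end{proof}

\section{Twisted quantizations}

A \emph{quantization} of a smooth symplectic variety is a Zariski sheaf of flat and complete $R$-algebras which deforms the structure sheaf, with commutator $h\{\ ,\ \}$ modulo $h^2$.
A coherent sheaf \emph{lifts} if it is the reduction of a flat and complete left module.
A quantization has a \emph{period} in $H^2_{\mathrm{dR}}[[h]]$, defined in \cite{BK}.
By construction, the period is additive under external products and changes sign for the opposite algebra.
We will use the following three results.

\begin{enumerate}
\item[(Q1)] For any $c\in H^{1,1}(X)$, there exists a quantization $\cQ_c$ of $X$ whose period has the form $\sigma+hc+\beta_c\bar\sigma$ with $\beta_c\in hR$ (theorem 1.8 of \cite{BK}).
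\item[(Q2)] Let $F$ be a smooth projective Lagrangian subvariety with trivial canonical bundle in a quantized symplectic variety.
A projectively flat bundle $E$ on $F$ lifts as soon as the period restricts on $F$ to $hc_1(E)/\mathrm{rk}(E)$ (\cite{BGKP} in rank one and \cite{BC} in general).
\item[(Q3)] If $h\gamma$ is the period of a quantization of $X$, then the components of $\sqrt{\mathrm{td}_X}\exp(-\gamma)$ in $H^i$ vanish for $i>d$.
This is the case of the structure sheaf in the main theorem of \cite{BG}.
It comes from the index theorem of \cite{BNT}, which identifies this class with a Chern character, because negative cyclic homology only contributes in degrees at most $d$ once $h$ is inverted.
\end{enumerate}

\begin{lem}\label{lines}
If $L$ is a line bundle on $X$ such that $(c-L,c-L)=(c,c)$, then $L$ lifts to $\cQ_c$.
\end{lem}

\begin{proof}
By \cite{NW}, there exist nonzero constants $C$ and $C'$ such that
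\[
\int_X\sqrt{\mathrm{td}_X}\exp(-\gamma)=C\bigl(1+C'(\gamma,\gamma)\bigr)^n
\]
for all classes $\gamma$ of degree two.
It follows from (Q3) that $(c,c)+2h^{-2}\beta_c(\sigma,\bar\sigma)$ does not depend on $c$.
Therefore $\beta_{c-L}=\beta_c$.

Now consider the quantization of $X\times X$ given by $\cQ_c$ and the opposite of $\cQ_{c-L}$.
The diagonal is Lagrangian, and the period restricts on it to $hc_1(L)$.
By (Q2), the line bundle $L$ lifts to a bimodule, and in particular to a left $\cQ_c$-module.
\end{proof}

We take $u<u'$ as in lemma \ref{ample}, a large integer $l$, and $w:=-luu'$.

\begin{dfn}
The \emph{twisted quantization} of $X$ attached to these choices is $\cQ:=\cQ_c$ with $c:=ae'+we$.
\end{dfn}

\begin{prop}\label{lift}
The sheaves $G_y$ for $y\in U$ lift to $\cQ$, and so do the line bundles
\[
L:=a(1-u)e'+(w-w/u)e\quad\text{and}\quad L':=a(1-u')e'+(w-w/u')e .
\]
Moreover, $u^n\det\RHom(L',G)-u'^n\det\RHom(L,G)$ is ample on $M$.
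\end{prop}

\begin{proof}
The classes $\sigma$, $\bar\sigma$ and $e$ vanish on a smooth fiber, so (Q2) applies to $G_y$.
The class $c-L=aue'+(w/u)e$ has the same square $2aw(e,e')$ as $c$, so lemma \ref{lines} applies to $L$, and likewise to $L'$.
The last assertion is lemma \ref{ample} with $v'-v=l(u'-u)$.
\end{proof}

\section{Vertical modules}\label{sechol}

We keep the twisted quantization $\cQ$, and refer to chapter 1 of \cite{KS} for generalities on formal deformations of sheaves of rings.

Given $R'$, we denote by $\cC$ the bounded derived category of coherent $\cQ\otimes_RR'$-modules.
Its objects are perfect because $X$ is smooth.
It is the limit of the categories $\cC_m$ of perfect complexes modulo $t^m$, and $\cC_1=\Db(X)$.

\begin{prop}\label{serre}
The category $\cC_m$ is smooth and proper over $R'_m$, and the endomorphisms of its identity functor are scalars.
There exist compatible isomorphisms of bimodules
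\[
\RHom(N,N')^\vee\simeq\RHom(N',N)[d]
\]
on the $\cC_m$, and hence on $\cC$.
\end{prop}

\begin{proof}
The quasi-coherent derived category of a nilpotent deformation of $X$ is compactly generated \cite{LV}, so $\cC_m$ reduces to $\cC_1$ by base change.
Smoothness and properness lift along nilpotent thickenings.
We have $\mathrm{HH}^0(X)=\mathbb C$ and
\[
\mathrm{HH}^1(X)=H^1(X,\cO_X)\oplus H^0(X,T_X)=0 .
\]
This gives $\mathrm{HH}^0(\cC_m)=R'_m$.
It also shows that the isomorphism between the Serre bimodule and the shifted diagonal bimodule lifts from $m$ to $m+1$.
\end{proof}

We let $\cD$ be the colimit over $R'$ of the categories $\cC[1/h]$.
It is $k$-linear, its morphism complexes are finite dimensional, and it satisfies Serre duality in dimension $d$.
It has a standard bounded t-structure.
Every object of the heart is represented, for some $R'$, by a flat coherent module, which we call a \emph{lattice}.

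\begin{dfn}
A \emph{vertical module} is an object of the heart of $\cD$ whose lattices are supported on finitely many fibers of $f$.
\end{dfn}

Vertical modules form a Serre subcategory $\cA$ of the heart.

\begin{prop}
Every object of $\cA$ has finite length.
\end{prop}

\begin{proof}
Consider the $H$-degree of the $n$-dimensional cycle of the reduction of a lattice modulo $t$.
It depends neither on the lattice nor on $R'$, and it is additive.
A lattice is also a flat $\cQ$-module over $R$, so its support is coisotropic by Gabber's theorem \cite{Gab}.
Hence the degree of a nonzero object is a positive integer.
\end{proof}

\section{Quantized moduli spaces}\label{secmod}

We now deform $M$ along with the structure sheaf of $X$.

\begin{prop}
There exists a projective $R$-scheme $\cM$ with special fiber $M$, such that $\cM_m$ is a fine moduli space for the objects of $\cC_m$ whose reduction lies in $M$.
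It is smooth over $R$ along $U$.
\end{prop}

\begin{proof}
By \cite{TV}, the objects of $\cC_m$ form a locally algebraic stack, whose formation commutes with base change.
Consider the open substack whose special fiber is the stack of the stable sheaves in $M$.
These objects have only scalar endomorphisms and no negative extensions.
The substack is therefore a $\mathbb G_m$-gerbe over an algebraic space $\cM_m$, which is a scheme because it is a thickening of $M$.
The gerbe is trivialized by $\det\RHom(\cQ,-)$, which has weight $\chi=1$.
We obtain compatible universal objects $\cG$.
By proposition \ref{lift}, an ample line bundle of $M$ lifts compatibly to all the $\cM_m$.
Grothendieck's existence theorem provides $\cM$.

Since $U$ is smooth, the formal completion of $\cM$ is, locally along $U$, defined by an ideal $I\subset(h)$ inside a smooth formal lifting of $U$.
Suppose that $I$ contains $h^ig$ with $g\not\equiv0\bmod h$.
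Then no $R$-point of $\cM$ passes through a point where $g$ does not vanish.
This contradicts proposition \ref{lift}, so $I=0$.
\end{proof}

We let $\cY'$ be the reduced irreducible component of $\cM$ which contains $U$, and $Y'$ its geometric generic fiber.
This is an integral projective variety of dimension $d$.
Let $Y\to Y'$ be any birational morphism with $Y$ smooth and projective.
A point $y\in Y$ specializes to a point of $M$, and we write $b(y)\in B$ for the support of the latter.
The points with $b(y)\in B^\circ$ are those that specialize into $U$, and they are Zariski dense.

Choose a flat projective model $\cY\to\cY'$ of $Y$ over some $R'$.
For $E\in\Db(\cY)$, the direct images on $X$ of the complexes $\cG\otimes E_m$ define an object of $\cC$.
This construction is compatible with direct images between models, and gives a functor
\[
\Phi:\Db(Y)\to\cD .
\]
Since $Y$ is smooth and projective, $\Phi$ has a left adjoint $\Phi^*$ and a right adjoint $\Phi^!$.
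By Serre duality, $\Phi^!\simeq\omega_Y\otimes\Phi^*$.
We denote the adjunction maps by
\[
\eta:\id\to\Phi\Phi^*,\quad\epsilon:\Phi^*\Phi\to\id,\quad\eta':\id\to\Phi^!\Phi,\quad\epsilon':\Phi\Phi^!\to\id .
\]
A section $s$ of $\omega_Y$ gives a map $\tau_s:=\epsilon'\circ\Phi(s):\Phi\Phi^*\to\id$.

We write $\cD_\cA\subset\cD$ for the complexes with cohomology in $\cA$, and $\Db_W(Y)$ for the complexes supported on a closed subset $W$.

\begin{dfn}
A closed subset $W\subset Y$ is \emph{small} if $\Phi$ sends $\Db_W(Y)$ into $\cD_\cA$.
\end{dfn}

\begin{lem}\label{small}
If $b$ takes finitely many values on $W$, then $W$ is small.
\end{lem}

\begin{proof}
It is sufficient to consider a coherent sheaf $E$ on $W$.
It extends to a coherent sheaf on the closure of $W$ in a model $\cY$.
Every point of the special fiber of this closure is the specialization of a point of $W$.
Hence $\Phi(E)$ is supported on the fibers over $b(W)$.
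\end{proof}

\begin{prop}\label{axioms}
The functor $\Phi$ has the following properties.
\begin{enumerate}
\item[(a)] For all $y\in Y$, the object $\cG_y:=\Phi(\cO_y)$ belongs to $\cA$.
\item[(b)] For all $N\in\cA$, the support of $\Phi^*N$ is small.
\item[(c)] The map $\epsilon$ is an isomorphism on $\cO_y$ for at least one point $y$.
\item[(d)] For all $s\in H^0(Y,\omega_Y)$, the map $\tau_s\circ\eta$ is a scalar.
\end{enumerate}
More precisely, (c) holds whenever $b(y)\in B^\circ$ and $Y\to Y'$ is an isomorphism above the image of $y$.
\end{prop}

\begin{proof}
The point $y$ defines an $R'$-point of $\cM$, and thus an object of $\cC$ whose derived reduction is a sheaf on the fiber over $b(y)$.
Such an object is a flat module, which proves (a).
If $y$ is in the support of $\Phi^*N$, then $\RHom(N,\cG_y)\neq0$, so the fiber over $b(y)$ meets the support of $N$.
Hence (b) follows from lemma \ref{small}.

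For (c), we must show that
\[
\RHom(\cO_y,\cO_{y'})\to\RHom(\cG_y,\cG_{y'})
\]
is an isomorphism for all $y'$.
If $b(y')\neq b(y)$, both sides vanish.
Otherwise, the images of $y$ and $y'$ in $Y'$ extend to sections of $\cY'$ that pass through $U$, where $\cY'$ is smooth.
Our map then comes from a map of perfect complexes over $R'$.
This one is an isomorphism modulo $t$ by proposition \ref{conv}, and so it is an isomorphism.

For (d), we note that the adjoints already exist on the model.
With $\RHom$ taken along $X$, and $\omega^\bullet$ the relative dualizing complex of $\cY$, they are
\[
\Phi^*N=\RHom(N,\cG)^\vee\quad\text{and}\quad\Phi^!N=\RHom(\cG,N)\otimes\omega^\bullet\simeq\Phi^*N\otimes\omega^\bullet[-d].
\]
These formulas and the adjunction maps make sense modulo $t^m$, compatibly with $m$.
After multiplication by a power of $t$, the section $s$ extends to a map $\cO_\cY\to\omega^\bullet[-d]$.
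Then $\tau_s\circ\eta$ comes from a compatible system of endomorphisms of the identity functors of the $\cC_m$.
We conclude with proposition \ref{serre}.
\end{proof}

\section{The center}\label{seccenter}

In this section, $\cD$ may be any $k$-linear dg category with finite dimensional morphism complexes, Serre duality in dimension $d$ and a bounded t-structure, and $\cA$ any Serre subcategory of the heart whose objects have finite length.
We let $Y$ be a smooth connected projective variety of dimension $d$, and $\Phi:\Db(Y)\to\cD$ a functor with properties (a)--(d) of proposition \ref{axioms}.
Functors defined on $\Db(Y)$ are given by kernels \cite{Toen}, so they may be restricted to open subsets of $Y$.

We denote by $V$ the set of all $y$ such that $\epsilon$ is an isomorphism on $\cO_y$.
Its complement is the projection of the support of a complex on $Y\times Y$.
Thus $V$ is open, and it is dense by (c).

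\begin{lem}\label{retract}
There exists a section $s$ of $\omega_Y$, without zeros on $V$, such that $\tau_s\circ\eta=\id$.
\end{lem}

\begin{proof}
If $y\in V$, then $\Phi$ is bijective on $\Ext^\bullet(\cO_y,\cO_{y'})$ for all $y'$.
For $y'\neq y$, Serre duality then gives $\Ext^\bullet(\cG_{y'},\cG_y)=0$.
It follows that $\eta'$ is also an isomorphism on $\cO_y$.
The composition
\[
\id\xrightarrow{\ \eta'\ }\Phi^!\Phi\simeq\omega_Y\otimes\Phi^*\Phi\xrightarrow{\ \epsilon\ }\omega_Y\otimes-
\]
is therefore given by a section $s$ of $\omega_Y$ without zeros on $V$.
For $y\in V$, the three maps $\eta$, $\Phi(s)$ and $\epsilon'$ are isomorphisms on $\cG_y$.
So the scalar in (d) is not zero, and we may rescale $s$.
\end{proof}

We fix this section and write $\tau:=\tau_s$.

\begin{dfn}
A \emph{cell} of $Y$ is a maximal connected small subset.
\end{dfn}

\begin{lem}\label{cells}
The cells form a partition of $Y$.
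The Jordan--H\"older factors of $\cG_y$ only depend on the cell of $y$.
\end{lem}

\begin{proof}
By d\'evissage, closed subsets and finite unions of small subsets are small.
If a smooth projective curve $C$ maps to a small subset, then $\Phi$ induces a map $K_0(C)\to K_0(\cA)$.
The target is a free abelian group, so this map kills the divisible group $\mathrm{Pic}^0(C)$.
Hence the class of $\cG_y$ is constant on any connected small subset.

Now let $N$ be the sum of the simple factors of $\cG_y$.
If $y'$ lies in a connected small subset containing $y$, then $\Hom(N,\cG_{y'})\neq0$.
All these subsets are therefore contained in the support of $\Phi^*N$, which is small by (b).
The connected component of $y$ in this support is the unique cell containing $y$.
\end{proof}

We write $\widehat Y_W$ for the formal completion of $Y$ along a cell $W$.
Our goal is the following result.

\begin{thm}\label{center}
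\begin{enumerate}
\item For any cell $W$, the ring $Z_W:=H^0(\widehat Y_W,\cO)$ is a complete noetherian normal local domain of dimension $d$.
Moreover, $\widehat Y_W$ is the completion along the closed fiber of a regular scheme $Y_W$ which is projective and birational over $Z_W$.
\item There exist vector bundles $\cV$ on the $Y_W$ such that $\Lambda_W:=\End(\cV)$ is a maximal Cohen--Macaulay $Z_W$-module, and an equivalence
\[
\cA\simeq\bigoplus_W\{\Lambda_W\text{-modules of finite length}\}.
\]
It sends $\Phi(E)$ to $H^0(E\otimes\cV)$ when $E$ is a sheaf of finite length, and the groups $\Ext^i$ in $\cD$ agree with those of modules.
\item The divisor of $s$ on $Y_W$ is exceptional over $Z_W$.
\end{enumerate}
\end{thm}

We begin by constructing a fiber functor.
The t-structure of $\cD_\cA$ extends to $\mathrm{Ind}(\cD_\cA)$, with heart $\mathrm{Ind}(\cA)$.
Let $I\in\mathrm{Ind}(\cA)$ be the sum of the injective hulls of the simple objects, one for each isomorphism class.
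By Brown representability, there exists $J\in\mathrm{Ind}(\cD_\cA)$ such that
\[
\Hom(N,J)=\Hom(H^0N,I)
\]
for all $N$.
It lies in nonnegative degrees and $H^0J=I$.
The functor
\[
T:=\RHom(-,J)^\vee:\cD_\cA\to\Db(k)
\]
is t-exact, and it is faithful on $\cA$.
By Yoneda's lemma,
\begin{equation}\label{yoneda}
H^i\REnd(T)\simeq\Hom(H^{-i}J,I).
\end{equation}
In particular, $\Lambda:=H^0\REnd(T)$ is the endomorphism algebra of the restriction of $T$ to $\cA$.
It is linearly compact, and $T$ identifies $\cA$ with the category of finite dimensional discrete $\Lambda$-modules.

By (b), the functors $\Phi$, $\Phi^*$ and $\Phi^!$ restrict to adjoint functors between $\bigoplus_W\Db_W(Y)$ and $\cD_\cA$.
The composition $T\Phi$ is always taken on this direct sum.

\begin{lem}\label{bundle}
There exists a vector bundle $\cV$ on each $\widehat Y_W$ such that $T\Phi(E)=\RG(E\otimes\cV)$ for $E\in\Db_W(Y)$.
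For any line bundle $L$ on $Y$, we have
\[
\RHom\bigl(T\Phi,T\Phi(L\otimes-)\bigr)=\prod_W\RG\bigl(\widehat Y_W,\cEnd(\cV)\otimes L\bigr).
\]
\end{lem}

\begin{proof}
The category $\Db_W(Y)$ is the colimit of the $\Db(W')$, where $W'$ runs through the infinitesimal neighborhoods of $W$.
For a proper scheme $W'$, the category of functors $\Db(W')\to\Db(k)$ is equivalent to the category of perfect complexes on $W'$, through the pairing $\RG(-\otimes-)$ \cite{BNP}.
We thus obtain a compatible system of perfect complexes.
Their fibers $T(\cG_y)$ lie in degree zero by (a), so they are vector bundles.
\end{proof}

\begin{prop}\label{key}
Composition with $\Phi$ induces an isomorphism of topological algebras
\[
\Lambda\simeq\prod_WH^0\bigl(\widehat Y_W,\cEnd(\cV)\bigr).
\]
Moreover, the Yoneda groups $\Ext^i$ of $\cA$ agree with those of $\cD$.
\end{prop}

\begin{proof}
Let $\iota:\REnd(T)\to\REnd(T\Phi)$ be composition with $\Phi$.
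We define a map in the other direction by
\[
\rho(\alpha):=T\tau\circ\alpha\Phi^*\circ T\eta .
\]
By naturality, $\rho\iota$ is multiplication by $T(\tau\eta)$, and so it is the identity on cohomology.
By lemma \ref{bundle}, $\REnd(T\Phi)$ has no negative cohomology.
The same then holds for $\REnd(T)$, and \eqref{yoneda} shows that $J=I$.
Therefore $\Hom(N,I[i])=0$ for $N\in\cA$ and $i>0$.
Injective resolutions in $\mathrm{Ind}(\cA)$ then compute the morphisms of $\cD$, which proves the second assertion.

Next we show that $\iota\rho(\alpha)=\alpha$ when $\alpha$ has degree zero.
We have
\[
\iota\rho(\alpha)=T(\tau\Phi)\circ\alpha\Phi^*\Phi\circ T(\eta\Phi)
\quad\text{and}\quad
\alpha=T(\Phi\epsilon)\circ\alpha\Phi^*\Phi\circ T(\eta\Phi),
\]
the second formula being a consequence of naturality and of $\Phi\epsilon\circ\eta\Phi=\id$.
So we need to compare the two morphisms of kernels
\[
\tau\Phi,\ \Phi\epsilon:\Phi\Phi^*\Phi\to\Phi .
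\]
Over $V$, the map $\eta\Phi$ is an isomorphism.
Also, an endomorphism of the kernel of $\Phi$ over $V$ is a function on $V$, because $\End(\cG_y)=k$ there and negative extensions vanish.
By lemma \ref{retract}, the function $\tau\Phi\circ\eta\Phi$ is equal to $1$.
Hence $\tau\Phi$ and $\Phi\epsilon$ agree over $V$.
Their difference is therefore killed by a nonzero section $g$ of some line bundle $L$ on $Y$.
It follows that
\[
g\cdot(\iota\rho(\alpha)-\alpha)=0\quad\text{in}\quad\prod_WH^0\bigl(\widehat Y_W,\cEnd(\cV)\otimes L\bigr).
\]
Since $g$ is not a zero divisor on $\widehat Y_W$, we get $\iota\rho(\alpha)=\alpha$.

Finally, the restriction of $\iota(\lambda)$ to a neighborhood $W'$ is determined by the action of $\lambda$ on $T\Phi(\cO_{W'}(j))$ for one large $j$.
Thus $\iota$ is continuous, and a continuous bijection of linearly compact spaces is a homeomorphism.
\end{proof}

\begin{proof}[Proof of theorem \ref{center}]
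We fix $W$ and write $Z:=Z_W$ and $\Lambda_W:=H^0(\widehat Y_W,\cEnd(\cV))$.

\emph{Finiteness.}
The kernel of the restriction of $\Lambda_W$ to the reduced scheme $W$ is topologically nilpotent and has finite codimension.
So $\Lambda_W$ has finitely many simple discrete modules.
Their groups $\Ext^1$ are finite dimensional, and therefore $\Lambda_W$ is topologically finitely generated.
Since $W$ is connected and $Y$ is smooth, $\Lambda_W$ embeds in a matrix algebra over $\widehat\cO_{Y,y}$ for $y\in W$.
The traces of its elements lie in $Z$.

By \cite{Pro}, the traces of the words in a finite set of matrices generate a finitely generated algebra $Z'$, and the $Z'$-algebra generated by the matrices is a finite module.
We apply this to topological generators of $\Lambda_W$.
The maximal ideal of $Z'$ formed by the functions vanishing on $W$ is topologically nilpotent.
After completing at this ideal, we obtain a finite $\widehat Z'$-module which maps to $\Lambda_W$ with dense and closed image.
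Hence $\Lambda_W$ and its submodule $Z$ are finite over $\widehat Z'$.
Thus $Z$ is a complete noetherian local domain, say with maximal ideal $\mathfrak m$, and the topology of $\Lambda_W$ is $\mathfrak m$-adic.

Proposition \ref{key} now gives the equivalence of the second assertion.
By the Artin--Rees lemma, extension groups between finite length modules are the same whether they are computed among finite length modules or among all modules.

\emph{Algebraization.}
We claim that $\mathfrak m$ generates an ideal of definition of $\widehat Y_W$.
If not, there exist $y\in W$ and an arc $\gamma:\mathrm{Spec}\,k[[z]]\to\mathrm{Spec}\,\widehat\cO_{Y,y}$, centered at $y$ and not contained in $W$, such that $\gamma^*\mathfrak m=0$.
Set $E_j:=\gamma_*(k[z]/z^j)$.
The spaces $T\Phi(E_j)=\gamma^*\cV/z^j$ are modules of unbounded dimension over the finite dimensional algebra $\Lambda_W/\mathfrak m\Lambda_W$.
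Their socles therefore have unbounded dimension.
On the other hand, if $N$ is the sum of the simple $\Lambda_W$-modules, then
\[
\Hom(N,\Phi E_j)=\Hom(\gamma^*\Phi^*N,k[z]/z^j).
\]
The support of $\Phi^*N$ is small, so it is contained in $W$ near $y$.
Hence the perfect complex $\gamma^*\Phi^*N$ is torsion, and the right hand side has bounded dimension.
This contradiction proves the claim.

By Grothendieck's existence theorem, $\widehat Y_W$ and $\cV$ come from a projective $Z$-scheme $Y_W$ with $H^0(Y_W,\cO)=Z$.
Its completed local rings at closed points are those of $Y$, so it is regular and integral of dimension $d$.
In particular, $Z$ is normal and $\dim Z\leq d$.

\emph{Depth.}
For a $\Lambda_W$-module $N$ of finite length, Serre duality gives
\[
\Ext^i(N,\Lambda_W)=\varprojlim_j\Ext^i(N,\Lambda_W/\mathfrak m^j)=\Bigl(\varinjlim_j\Ext^{d-i}(\Lambda_W/\mathfrak m^j,N)\Bigr)^\vee=H^{d-i}_{\mathfrak m}(N)^\vee .
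\]
This vanishes for $i<d$.
Taking $N=\Lambda_W/\mathfrak m^j$ and passing to the colimit, we find $H^i_{\mathfrak m}(\Lambda_W)=0$ for $i<d$.
Therefore $\dim Z=d$ and $\Lambda_W$ is maximal Cohen--Macaulay.
The map $Y_W\to\mathrm{Spec}\,Z$ is then generically finite, and it is birational because $H^0(Y_W,\cO)=Z$.

\emph{The divisor of $s$.}
For $\beta:T\Phi\to T\Phi(\omega_Y\otimes-)$, we set $\rho'(\beta):=T\epsilon'\circ\beta\Phi^*\circ T\eta$.
By naturality, $\rho'$ is $\Lambda$-linear on the left.
Moreover $\rho'(s\alpha)=\rho(\alpha)$.
Thus the map
\[
s:\Lambda_W\to H^0\bigl(Y_W,\cEnd(\cV)\otimes\omega_Y\bigr)
\]
has a $Z$-linear left inverse.
Both sides are torsion free of the same rank, so it is bijective.
Hence $s$ has no zeros on the open subset where $Y_W\to\mathrm{Spec}\,Z$ is an isomorphism.
The complement of this subset in $\mathrm{Spec}\,Z$ has codimension at least two.
\end{proof}

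\begin{cor}\label{nccr}
We have $\Lambda_W=\End_{Z_W}(P)$ for a reflexive module $P$ of the same rank as $\cV$, and $\Lambda_W$ has global dimension $d$.
\end{cor}

\begin{proof}
Let $P$ be the reflexive hull of $H^0(Y_W,\cV)$.
The two algebras are reflexive and agree in codimension one.
By Serre duality, the groups $\Ext^i$ between simple modules vanish for $i>d$, and they do not all vanish for $i=d$.
\end{proof}

This proves the first assertion of theorem \ref{main}.

\begin{cor}\label{kappa}
For any line bundle $L$ on $Y$, the numbers $h^0(Y,L+mK_Y)$ with $m\geq0$ are bounded.
\end{cor}

\begin{proof}
Let $D$ be the divisor of $s$.
For a given cell $W$, the $Z_W$-modules $H^0(Y_W,L(mD))$ increase with $m$.
Since $D$ is exceptional, they are contained in the reflexive hull of $H^0(Y_W,L)$, so they stabilize.
Choose finitely many cells meeting all the components of $D$, and $m_0$ beyond which all of them have stabilized.
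Then any global section of $L(mD)$ is a section of $L(m_0D)$.
\end{proof}

\section{Minimal models}

We return to the situation of section \ref{secmod}, and choose the resolution $Y\to Y'$ to be an isomorphism over the smooth locus.
By proposition \ref{axioms}, every point that specializes into $U$ belongs to $V$.
After base change to some $R'$, there is therefore a smooth open subscheme $\cU\subset\cY'$ with special fiber $U$ such that $s$ has no zeros on its generic fiber.

We use the basic results on klt singularities and minimal models for projective schemes over $R'$, for which we refer to \cite{Mur,LM}.

\begin{prop}\label{model}
After base change, $\cU$ is a dense open subscheme of a normal flat projective $R'$-scheme $\cX$ with $K_\cX\sim_{\mathbb Q}0$, whose special fiber $X_0$ is a normal variety with canonical singularities and trivial canonical class.
\end{prop}

\begin{proof}
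By lemma \ref{retract} and corollary \ref{kappa}, $K_Y$ is effective of numerical dimension zero.
Hence $Y$ has a $\mathbb Q$-factorial terminal projective model with trivial canonical class \cite{Nak,Dru}.
By the main theorem of \cite{KNX}, after base change, this model is the generic fiber of a projective scheme $\cX^1$ such that $K_{\cX^1}\sim_{\mathbb Q}0$ and the special fiber is a reduced dlt boundary.
In particular $\cX^1$ is klt, and it has rational singularities.
We may assume that it is $\mathbb Q$-factorial.

We first check that every prime divisor of $\cU$ appears on $\cX^1$.
For a horizontal divisor, this holds because $s$ vanishes along all the exceptional divisors over a terminal model.
For $U$, we take a resolution $\widetilde\cX$ dominating $\cX^1$ and $\cY'$, on which the divisor $\widetilde X$ corresponding to $U$ is smooth.
The map
\[
H^d(\cX^1,\cO)=H^d(\widetilde\cX,\cO)\to H^d(\widetilde X,\cO)=H^d(X,\cO)\neq0
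\]
is surjective, since the fibers of $\widetilde\cX$ have dimension $d$.
So the image of $\widetilde X$ in $\cX^1$ has dimension $d$.

Let $D$ be a general hyperplane section of $\cY'$ and $D^1$ its strict transform on $\cX^1$.
Inside the common function field, we have
\[
H^0(\cY',mD)\subset H^0(\cX^1,mD^1)\subset H^0(\cU,mD).
\]
The first inclusion holds because $D$ is general, and the second one by the previous paragraph.
The section ring of $D^1$ is finitely generated, since $\cX^1$ is klt with torsion canonical class and $D^1$ is big.
Let $\cX$ be its Proj.
The inclusions show that $\cU\to\cX$ is an everywhere defined, quasi-finite and birational map, hence an open immersion.

The birational contraction $\cX^1\dashrightarrow\cX$ is crepant.
Therefore $\cX$ is klt, the pair $(\cX,X_0)$ is log canonical, and $X_0$ is semi-log canonical.
On the normalization $X_1$ of the component of $X_0$ that contains $U$, adjunction gives $K_{X_1}+\Delta\sim_{\mathbb Q}0$, where $\Delta$ is effective and contains the conductor.
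But $\sigma^n$ is regular on any resolution of $X_1$.
It follows that $\Delta=0$, that $K_{X_1}$ is trivial, and that $X_1$ has canonical singularities.
Since $X_0$ is connected in codimension one and satisfies $S_2$, we obtain $X_0=X_1$.
\end{proof}

\begin{thm}\label{sharp}
The variety $Y$ is birational to a projective hyperk\"ahler manifold $X^\sharp$ which is deformation equivalent to $X$ and has a strictly smaller Picard number.
\end{thm}

\begin{proof}
Let $X'\to X_0$ be a $\mathbb Q$-factorial terminalization.
It is an isomorphism over $U$.
As $X'$ is a minimal model of $X$, it is a smooth hyperk\"ahler manifold (\cite{Nam2}, proposition 6.5 of \cite{GLR}).
It has the same deformation type and Picard number as $X$ \cite{Huy}.
By theorem 2.2 of \cite{Nam1}, the contraction extends to the Kuranishi families, over a finite surjective map $\mathrm{Def}(X')\to\mathrm{Def}(X_0)$.

We spread $\cX$ out to a flat projective family over a smooth complex variety $S$, in such a way that $\mathrm{Spec}\,R'\to S$ is dominant.
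Near the special point, we obtain a simultaneous resolution by deformations of $X'$ over an irreducible finite cover $\widetilde S$ of the germ of $S$.
Its fibers are K\"ahler and Moishezon, hence projective.
A very general fiber over $S$ is isomorphic, as a scheme, to the geometric generic fiber of $\cX$.
The latter thus has a projective hyperk\"ahler resolution $X^\sharp$, deformation equivalent to $X$.
The Picard number of $X^\sharp$ is the rank of the subgroup of $\mathrm{NS}(X')$ that remains of type $(1,1)$ over $\widetilde S$.

Suppose that this subgroup has full rank, and let $F\subset U$ be a fiber of $f$.
By \cite{Voi}, the Lagrangian submanifold $F$ deforms along the locus of $\mathrm{Def}(X')$ where $\mathrm{NS}(X')$ remains of type $(1,1)$.
The formal arc defined by $R'$ lifts to $\widetilde S$ after base change.
By the existence theorem, $F$ is then the special fiber of a smooth projective $R'$-subscheme of $\cU$.
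This is excluded by lemma \ref{nofiber} below.
\end{proof}

\begin{lem}\label{nofiber}
There is no abelian variety $F'\subset Y$ of dimension $n$ all of whose points specialize into a single fiber $F\subset U$.
\end{lem}

\begin{proof}
By lemma \ref{small}, $F'$ would lie in a cell $W$.
By lemma \ref{cells}, $b$ is constant on $W$, so all the points of $W$ specialize into $F$.
This implies that $W\subset V$ and $\dim W\leq n$.

The first fact shows that $\Phi^*\Phi\simeq\id$ on $\Db_W(Y)$.
The Grothendieck group of coherent sheaves on $W$ thus embeds in the Grothendieck group of $\Lambda_W$-modules of finite length, and it is finitely generated.
The second fact shows that $F'$ is an irreducible component of $W$.
So the same group maps onto the Picard group of a dense open subset of $F'$.
This is a quotient of $\mathrm{Pic}(F')$ by a finitely generated subgroup, and it is uncountable.
\end{proof}

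\section{Twisted Simpson correspondence}

We assume in this section that $X$ has Picard number two, so that $X^\sharp$ has Picard number one.
We now choose the resolution $Y\to Y'$ so that there is a birational morphism $\pi:Y\to X^\sharp$.
The results of section \ref{seccenter} apply to it.
Since $\omega_{X^\sharp}$ is trivial, the divisor of $s$ has the same support as the exceptional divisor of $\pi$.

\begin{lem}\label{theta}
There exists a nonzero nef class $\theta\in\mathrm{NS}(Y)_{\mathbb Q}$ such that, for an irreducible curve $C$, we have $\theta\cdot C=0$ if and only if $C$ is contained in a cell.
\end{lem}

\begin{proof}
By proper base change, the class of $\vartheta$ in $H^2(M,\mathbb Q_\ell(1))$ extends to $\cM$, and we can pull it back to $Y$.
Its degree on $C$ is the degree of $\vartheta$ on the specialization of the image of $C$.
This specialization is a connected effective cycle.
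By proposition \ref{moduli}, the degree is a nonnegative integer, and it vanishes exactly when $b$ is constant on $C$.
By lemmas \ref{small} and \ref{cells}, this means that $C$ lies in a cell.

Numerical and homological equivalence coincide for one-cycles with rational coefficients in characteristic zero.
So this degree is given by a class $\theta\in\mathrm{NS}(Y)_{\mathbb Q}$.
It is not zero because $b$ is not constant.
\end{proof}

We can now identify the centers and prove the \emph{Azumaya splitting}.

\begin{thm}\label{split}
The cells are the fibers of $\pi$.
If $W=\pi^{-1}(x)$, then $Z_W=\widehat\cO_{X^\sharp,x}$ and $\Lambda_W=\End_{Z_W}(P)$ for a free module $P$ of the same rank as $\cV$.
\end{thm}

\begin{proof}
The class $\alpha:=\pi_*\theta$ is pseudoeffective, so it is either zero or ample.
Write $\theta=\pi^*\alpha-E$, where $E$ is a $\pi$-exceptional $\mathbb Q$-divisor.
Since $\theta$ is nef, the negativity lemma for $\pi$ gives $E\geq0$.

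Let $W$ be a cell.
The divisor $E$ is supported on the divisor of $s$, so its pull back to $Y_W$ is exceptional over $Z_W$ by theorem \ref{center}.
For a curve $C\subset W$, we have $E\cdot C=\pi^*\alpha\cdot C\geq0$.
The negativity lemma for $Y_W\to\mathrm{Spec}\,Z_W$ now gives $E\leq0$ near $W$.
Since the cells cover $Y$, we get $E=0$.

Thus $\theta=\pi^*\alpha$ with $\alpha$ ample, and the curves contained in cells are exactly the curves contracted by $\pi$.
Cells and fibers are connected and projective, so they coincide.
The theorem on formal functions computes $Z_W$, which is therefore regular.
The maximal Cohen--Macaulay module $\Lambda_W$ is then free.
By theorem 4.4 of \cite{AG}, a reflexive module over a regular local ring is free as soon as its endomorphism ring is.
We conclude with corollary \ref{nccr}.
\end{proof}

\begin{thm}[Twisted Simpson correspondence]\label{simpson}
The birational map $X^\sharp\dashrightarrow Y'$ is a morphism, and the corresponding functor
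\[
\Phi:\Db(X^\sharp)\to\cD
\]
is an equivalence.
It identifies sheaves of finite length with vertical modules.
\end{thm}

\begin{proof}
By theorem \ref{split}, the matrix algebra $\Lambda_W$ has a unique simple module, whose dimension is the rank of $\cV$.
Therefore the $\cG_y$ with $y\in W$ are simple and isomorphic to each other.
An isomorphism $\cG_y\simeq\cG_{y'}$ can be rescaled to a map of lattices which is nonzero modulo $t$.
The reductions are stable with the same Hilbert polynomial, so this map is an isomorphism, and $y$ and $y'$ have the same image in $\cM$.
Hence $Y\to Y'$ contracts the fibers of $\pi$ and factors through $X^\sharp$.

We may now apply sections \ref{secmod} and \ref{seccenter} with $Y=X^\sharp$.
The class of lemma \ref{theta} becomes the ample class $\alpha$, so the cells are points.
For such a cell $\{x\}$, the bundle $\cV$ is a free $\widehat\cO_{X^\sharp,x}$-module, and $\Phi$ is given on sheaves of finite length by the Morita equivalence $E\mapsto E\otimes\cV$.
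By theorem \ref{center}, $\Phi$ thus induces an equivalence from sheaves of finite length to $\cA$ which preserves all the groups $\Ext^i$.
It follows that $\epsilon$ is an isomorphism on every $\cO_x$, and so $\Phi$ is fully faithful.

Finally, by lemma \ref{retract}, every object $N$ of $\cD$ is a direct factor of $\Phi\Phi^*N$.
Since idempotents split in $\Db(X^\sharp)$, the functor $\Phi$ is essentially surjective.
\end{proof}

This finishes the proof of theorem \ref{main}.
In more concrete terms, the quantization does not distinguish singular fibers from smooth ones:

\begin{cor}
Every fiber of $f$ supports a simple vertical module.
If $N$ is such a module, then $\Ext^\bullet(N,N)$ is an exterior algebra on $2n$ generators of degree one, and $N$ has a lattice whose reduction is a stable sheaf with the same Chern character as the $G_y$.
If $N'$ is another simple vertical module, not isomorphic to $N$, then $\Ext^\bullet(N,N')=0$.
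\end{cor}

\begin{proof}
The special fiber of $\cY'$ is proper and contains $U$, so it maps onto $B$.
Each of its points is the specialization of a point of $X^\sharp$.
The rest holds because the simple vertical modules are the $\Phi(\cO_x)$.
\end{proof}

\begin{rmk}[Remarks]
\begin{enumerate}
\item The hypothesis on the Picard number was only used in this last section.
In general, $\Lambda_W$ is a matrix algebra whenever $Z_W$ is regular, by the argument of theorem \ref{split}.
We do not know whether the quantization can always be chosen so that all the $Z_W$ are regular.
\item The equivalence is obtained after inverting $h$.
We do not claim that it specializes to an autoequivalence of $\Db(X)$: the proof relies on the finite length of vertical modules, which fails at $h=0$.
\end{enumerate}
\end{rmk}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{BGKP16}\small

\bibitem[ADM16]{ADM} N.~Addington, W.~Donovan, C.~Meachan. Moduli spaces of torsion sheaves on K3 surfaces and derived equivalences. \emph{J. Lond. Math. Soc.} 93 (2016).
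\bibitem[Ari13]{Ari} D.~Arinkin. Autoduality of compactified Jacobians for curves with plane singularities. \emph{J. Algebraic Geom.} 22 (2013).
\bibitem[ABP13]{ABP} D.~Arinkin, J.~Block, T.~Pantev. $*$-quantizations of Fourier--Mukai transforms. \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem[AG60]{AG} M.~Auslander, O.~Goldman. Maximal orders. \emph{Trans. Amer. Math. Soc.} 97 (1960).
\bibitem[BC17]{BC} V.~Baranovsky, T.~Chen. Quantization of vector bundles on Lagrangian subvarieties. arXiv:1701.01542.
\bibitem[BG]{BG} V.~Baranovsky, V.~Ginzburg. Chern character of quantizable sheaves. Preprint.
\bibitem[BGKP16]{BGKP} V.~Baranovsky, V.~Ginzburg, D.~Kaledin, J.~Pecharich. Quantization of line bundles on Lagrangian subvarieties. \emph{Selecta Math.} 22 (2016).
\bibitem[BBP07]{BBP} O.~Ben-Bassat, J.~Block, T.~Pantev. Non-commutative tori and Fourier--Mukai duality. \emph{Compos. Math.} 143 (2007).
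\bibitem[BNP17]{BNP} D.~Ben-Zvi, D.~Nadler, A.~Preygel. Integral transforms for coherent sheaves. \emph{J. Eur. Math. Soc.} 19 (2017).
\bibitem[BB07]{BB} R.~Bezrukavnikov, A.~Braverman. Geometric Langlands correspondence for $\mathcal D$-modules in prime characteristic: the $GL(n)$ case. \emph{Pure Appl. Math. Q.} 3 (2007).
\bibitem[BK04]{BK} R.~Bezrukavnikov, D.~Kaledin. Fedosov quantization in algebraic context. \emph{Mosc. Math. J.} 4 (2004).
\bibitem[BNT02]{BNT} P.~Bressler, R.~Nest, B.~Tsygan. Riemann--Roch theorems via deformation quantization I, II. \emph{Adv. Math.} 167 (2002).
\bibitem[Bri98]{Bri} T.~Bridgeland. Fourier--Mukai transforms for elliptic surfaces. \emph{J. Reine Angew. Math.} 498 (1998).
\bibitem[BKR01]{BKR} T.~Bridgeland, A.~King, M.~Reid. The McKay correspondence as an equivalence of derived categories. \emph{J. Amer. Math. Soc.} 14 (2001).
\bibitem[DP08]{DP} R.~Donagi, T.~Pantev. Torus fibrations, gerbes, and duality. \emph{Mem. Amer. Math. Soc.} 193 (2008).
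\bibitem[Dru11]{Dru} S.~Druel. Quelques remarques sur la d\'ecomposition de Zariski divisorielle sur les vari\'et\'es dont la premi\`ere classe de Chern est nulle. \emph{Math. Z.} 267 (2011).
\bibitem[Gab81]{Gab} O.~Gabber. The integrability of the characteristic variety. \emph{Amer. J. Math.} 103 (1981).
\bibitem[GLR13]{GLR} D.~Greb, C.~Lehn, S.~Rollenske. Lagrangian fibrations on hyperk\"ahler manifolds: on a question of Beauville. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013).
\bibitem[GLQ17]{GLQ} M.~Gros, B.~Le Stum, A.~Quir\'os. Twisted divided powers and applications. arXiv preprint (2017).
\bibitem[HS26]{HS} M.~Hartlieb, S.~Shah. Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations. arXiv:2608.13403.
\bibitem[Huy99]{Huy} D.~Huybrechts. Compact hyperk\"ahler manifolds: basic results. \emph{Invent. Math.} 135 (1999).
\bibitem[HL10]{HL} D.~Huybrechts, M.~Lehn. \emph{The geometry of moduli spaces of sheaves}, 2nd ed. Cambridge Univ. Press, 2010.
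\bibitem[IR08]{IR} O.~Iyama, I.~Reiten. Fomin--Zelevinsky mutation and tilting modules over Calabi--Yau algebras. \emph{Amer. J. Math.} 130 (2008).
\bibitem[KW07]{KW} A.~Kapustin, E.~Witten. Electric-magnetic duality and the geometric Langlands program. \emph{Commun. Number Theory Phys.} 1 (2007).
\bibitem[KS12]{KS} M.~Kashiwara, P.~Schapira. Deformation quantization modules. \emph{Ast\'erisque} 345 (2012).
\bibitem[KLSV18]{KLSV} J.~Koll\'ar, R.~Laza, G.~Sacc\`a, C.~Voisin. Remarks on degenerations of hyper-K\"ahler manifolds. \emph{Ann. Inst. Fourier} 68 (2018).
\bibitem[KNX15]{KNX} J.~Koll\'ar, J.~Nicaise, C.~Xu. Semi-stable extensions over 1-dimensional bases. arXiv:1510.02446.
\bibitem[Kov00]{Kov} S.~Kov\'acs. A characterization of rational singularities. \emph{Duke Math. J.} 102 (2000).
\bibitem[LV13]{LV} W.~Lowen, M.~Van den Bergh. On compact generation of deformed schemes. \emph{Adv. Math.} 244 (2013).
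\bibitem[LM22]{LM} S.~Lyu, T.~Murayama. The relative minimal model program for excellent algebraic spaces and analytic spaces in equal characteristic zero. arXiv preprint (2022).
\bibitem[Mat00]{Mat1} D.~Matsushita. Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds. \emph{Math. Res. Lett.} 7 (2000).
\bibitem[Mat16]{Mat2} D.~Matsushita. On deformations of Lagrangian fibrations. In \emph{K3 surfaces and their moduli}, Birkh\"auser, 2016.
\bibitem[Muk78]{Muk1} S.~Mukai. Semi-homogeneous vector bundles on an abelian variety. \emph{J. Math. Kyoto Univ.} 18 (1978).
\bibitem[Muk81]{Muk2} S.~Mukai. Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves. \emph{Nagoya Math. J.} 81 (1981).
\bibitem[Mur21]{Mur} T.~Murayama. Relative vanishing theorems for $\mathbf Q$-schemes. arXiv preprint (2021).
\bibitem[Nak04]{Nak} N.~Nakayama. \emph{Zariski-decomposition and abundance}. MSJ Memoirs 14, 2004.
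\bibitem[Nam01]{Nam1} Y.~Namikawa. Deformation theory of singular symplectic $n$-folds. \emph{Math. Ann.} 319 (2001).
\bibitem[Nam06]{Nam2} Y.~Namikawa. On deformations of $\mathbb Q$-factorial symplectic varieties. \emph{J. Reine Angew. Math.} 599 (2006).
\bibitem[Nie03]{NW} M.~Nieper-Wi\ss kirchen. Hirzebruch--Riemann--Roch formulae on irreducible symplectic K\"ahler manifolds. \emph{J. Algebraic Geom.} 12 (2003).
\bibitem[OV07]{OV} A.~Ogus, V.~Vologodsky. Nonabelian Hodge theory in characteristic $p$. \emph{Publ. Math. IH\'ES} 106 (2007).
\bibitem[Pro76]{Pro} C.~Procesi. The invariant theory of $n\times n$ matrices. \emph{Adv. Math.} 19 (1976).
\bibitem[Sim92]{Sim1} C.~Simpson. Higgs bundles and local systems. \emph{Publ. Math. IH\'ES} 75 (1992).
\bibitem[Sim94]{Sim2} C.~Simpson. Moduli of representations of the fundamental group of a smooth projective variety I. \emph{Publ. Math. IH\'ES} 79 (1994).
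\bibitem[Tod09]{Toda} Y.~Toda. Deformations and Fourier--Mukai transforms. \emph{J. Differential Geom.} 81 (2009).
\bibitem[To\"e07]{Toen} B.~To\"en. The homotopy theory of dg-categories and derived Morita theory. \emph{Invent. Math.} 167 (2007).
\bibitem[TV07]{TV} B.~To\"en, M.~Vaqui\'e. Moduli of objects in dg-categories. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 40 (2007).
\bibitem[VdB04]{VdB} M.~Van den Bergh. Non-commutative crepant resolutions. In \emph{The legacy of Niels Henrik Abel}, Springer, 2004.
\bibitem[Voi92]{Voi} C.~Voisin. Sur la stabilit\'e des sous-vari\'et\'es lagrangiennes des vari\'et\'es symplectiques holomorphes. In \emph{Complex projective geometry}, Cambridge Univ. Press, 1992.

\end{thebibliography}

\end{document}
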